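\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Concentration of entropy dissipation]{Concentration of entropy dissipation for scalar conservation laws in two and three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} It is shown that a bounded entropy solution of a nondegenerate scalar conservation law in two or three space dimensions dissipates entropy only on its jump set. In these dimensions, this solves the concentration problem of De~Lellis, Otto and Westdickenberg. The proof is a broad-narrow argument for planks adapted to the characteristics, resembling Harris's argument for vertical projections in the Heisenberg group. It uses a divergence form of the endpoint multilinear Kakeya inequality, due to Serre, and a positive term which is discarded in Kruzhkov's proof of uniqueness. \end{abstract}
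\maketitle

\section{Introduction}
Let $f:\mathbb{R}\to\mathbb{R}^d$ be a flux, let $n=d+1$, and write $F(v)=(v,f(v))$. In the variable $x=(t,z)\in\mathbb{R}^n$, the conservation law $\partial_t u+\dv_z f(u)=0$ becomes $\dv F(u)=0$. A bounded function $u$ on an open set $\Omega\subseteq\mathbb{R}^n$ is an entropy solution if, for every $k\in\mathbb{R}$, the distribution
\[ m_k=-\tfrac12\dv\big[\sgn(u-k)\left(F(u)-F(k)\right)\big] \]
is a non-negative measure. The entropy dissipation measure of $u$ is $\mu=\int m_k\,dk$, and the jump set of $u$ is
\[ J=\Big\{x\in\Omega:\limsup_{r\to0^+}r^{-d}\mu(B(x,r))>0\Big\}. \]
The main result is the following.

\begin{theorem}\label{maintheorem} Let $d\in\{2,3\}$, and suppose that $f\in C^{d+2}$ satisfies
\begin{equation}\label{wronskian} \det\big(f''(v),\dotsc,f^{(d+1)}(v)\big)\neq0\quad\text{for a.e.~}v\in\mathbb{R}. \end{equation}
Then $\mu(\Omega\setminus J)=0$ for every bounded entropy solution $u$ on $\Omega$. \end{theorem}

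Condition \eqref{wronskian} implies that $f$ is genuinely nonlinear, meaning that $\{v:\xi\cdot F'(v)=0\}$ is a null set for each $\xi\neq0$. It holds for every genuinely nonlinear analytic flux, such as that of the multidimensional Burgers equation. More generally, it holds for every $C^\infty$ flux satisfying the nondegeneracy condition of Lions, Perthame and Tadmor \cite{LPT}, since the determinant then has isolated zeros.

For genuinely nonlinear fluxes in any dimension, De~Lellis, Otto and Westdickenberg \cite{DOW} proved that $J$ is countably $d$-rectifiable, that $u$ has strong one-sided traces at $\mathcal{H}^d$-a.e.~point of $J$, and that $u$ has vanishing mean oscillation at every point outside $J$. They left open whether $\mu$ is concentrated on $J$, as it is when $u$ has bounded variation; see also the survey \cite{COW}. For $d=1$, concentration was proved by De~Lellis and Rivi\`ere \cite{DR} for fluxes with finitely many inflection points, and by Bianchini and Marconi \cite{BM} for all smooth fluxes. Marconi \cite{marconi} proved it for solutions of the one-dimensional Burgers equation with finite entropy production. For $d\geq2$, the strongest previous result known to me is due to Silvestre \cite{silvestre}, who showed that $u$ is continuous at each point outside $J$, and that $\mu$ vanishes outside the closure of $J$. This closure can be all of $\Omega$. The case $d\geq4$ is not settled here (see Remark~\ref{higher}).

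The scheme of the proof resembles that of Harris \cite{harris}, who showed that vertical projections of measures of dimension greater than 3 in the Heisenberg group are almost surely absolutely continuous. Building on F\"assler and Orponen \cite{FO} and on Zahl \cite{zahl}, he applied the broad-narrow method of Bourgain and Guth \cite{BG} to planks along light rays. The broad part is bounded outright, using the endpoint trilinear Kakeya inequality \cite{guth,CV}. The narrow part localises to thinner planks, where it rescales to a copy of the original problem with a gain.

The same geometry is present here. If $d=2$ and $f(v)=(v^2/2,v^3/6)$, then the characteristics have directions $(1,v,v^2/2)$, which are the light rays of \cite{harris}, and oscillations of amplitude $\delta$ live on planks with sides in the ratio $1:\delta:\delta^2$. A plank will be called narrow if it carries little dissipation at its own scale. A multilinear inequality of Serre \cite{serre} then localises the solution to a thinner plank, and rescaling gives a gain. The broad planks are bounded outright, but this requires an ingredient with no counterpart in \cite{harris}. A term discarded in Kruzhkov's doubling of variables \cite{kruzhkov} shows that $u$ rarely takes the values at which it dissipates nearby. A broad plank therefore contains a gap in the values of $u$, and by counting zeros it will be shown that this gap survives at all smaller scales.

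The broad estimate is Theorem~\ref{broad}. In Section~\ref{concentration} it is combined with the narrow rescaling to prove Theorem~\ref{maintheorem}, and a formula for the production of every entropy is deduced.

\section{Preliminaries}
Throughout, $n\in\{3,4\}$, $a=F'$, and $B_r$ is the open ball of radius $r$ about the origin in $\mathbb{R}^n$. Lebesgue measure is denoted by $\lvert\cdot\rvert$, and inequalities for $u$ on open sets are meant almost everywhere. Implicit constants depend only on $n$ unless stated otherwise. Let $\underline{u}(x)$ and $\overline{u}(x)$ be the essential lower and upper limits of $u$ at $x$, and let $m$ be the measure $dm_k(x)\,dk$ on $\Omega\times\mathbb{R}$.

Since $\dv F(u)=0$,
\begin{equation}\label{kinetic} m_k=-\dv\big[\chi_{\{u>k\}}(F(u)-F(k))\big],\qquad \partial_km_k=a(k)\cdot\nabla\chi_{\{u>k\}}. \end{equation}
The second identity is the kinetic formulation from \cite{LPT}. The measure $m_k$ vanishes on any open set on which $u\leq k$, and on any open set on which $u\geq k$. Hence
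\begin{equation}\label{support} (x,v)\in\supp m\quad\Longrightarrow\quad \underline{u}(x)\leq v\leq\overline{u}(x). \end{equation}

\begin{definition} A model flux is a function $F\in C^{n+1}([-2,2];\mathbb{R}^n)$ such that $a(w)$ is within $\epsilon_0$ of $(1,w,\dotsc,w^{n-1})$ in $C^n([-2,2])$, where $\epsilon_0>0$ is a small absolute constant. A normalised solution is an entropy solution with a model flux and with $\lvert u\rvert\leq1$. \end{definition}

Passing to divided differences in the determinant shows that a model flux satisfies
\begin{equation}\label{transverse} \lvert a(w_1)\wedge\dotsb\wedge a(w_n)\rvert\gtrsim\prod_{i<j}\lvert w_i-w_j\rvert. \end{equation}
Any flux satisfies \eqref{transverse}, with some constant, near a level at which the determinant in \eqref{wronskian} is nonzero. By \eqref{kinetic}, a normalised solution on $B(x,2r)$ satisfies
\begin{equation}\label{upper} \mu(B(x,r))\lesssim r^{n-1}. \end{equation}

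The rescalings are as follows. Let $v_0$ be a level at which the determinant in \eqref{wronskian} is nonzero, and let $A=A_{v_0,\delta}$ be the matrix with columns $\delta^ia^{(i)}(v_0)/i!$ for $0\leq i\leq n-1$. Given $x_0\in\mathbb{R}^n$ and $T>0$, let
\begin{equation}\label{rescale} \widetilde{u}(y)=\frac{u(x_0+TAy)-v_0}{\delta},\qquad \widetilde{F}(w)=\frac{A^{-1}\left(F(v_0+\delta w)-F(v_0)\right)}{\delta}. \end{equation}
Then $\widetilde{u}$ is an entropy solution with flux $\widetilde{F}$. By Taylor's theorem, $\widetilde{F}$ is a model flux if $\delta$ is small enough. The threshold is absolute when $F$ is itself a model flux and $\lvert v_0\rvert\leq1$. For Borel sets $G$,
\begin{equation}\label{scaling} \begin{aligned} m_{v_0+\delta w}(x_0+TAG)&=\delta T^{n-1}\lvert\det A\rvert\,\widetilde{m}_w(G),\\ \mu(x_0+TAG)&=\delta^2T^{n-1}\lvert\det A\rvert\,\widetilde{\mu}(G). \end{aligned} \end{equation}
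Rescalings compose, since $A_{v_0,\delta}\widetilde{A}_{w,\rho}=A_{v_0+\delta w,\delta\rho}$, where $\widetilde{A}$ is defined using $\widetilde{F}$.

The next lemma says that a combination of $1$ and the components of a model flux cannot have $n+1$ approximate zeros unless it is small. Divided differences are denoted by $P[w_0,\dotsc,w_i]$, and repeated nodes are allowed.

\begin{lemma}\label{newton} Let $F$ be a model flux and let $P=b_0+b\cdot F$, where $b_0\in\mathbb{R}$ and $b\in\mathbb{R}^n$. For any $w_0,\dotsc,w_n\in[-1,1]$,
\[ \sup_{[-1,1]}\lvert P\rvert\lesssim\max_{0\leq i\leq n}\lvert P[w_0,\dotsc,w_i]\rvert. \] \end{lemma}
\begin{proof} Write $P=P_0+E$, where $P_0$ is a polynomial of degree at most $n$, and $\lVert E\rVert_{C^n}\lesssim\epsilon_0\sup\lvert P_0\rvert$. The inequality holds for $P_0$ by Newton's interpolation formula, and the contribution of $E$ can be absorbed if $\epsilon_0$ is small. \end{proof}

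The following is the velocity averaging lemma from \cite{LPT}. The proof is recalled to make the uniformity clear.

\begin{lemma}\label{averaging} There is an absolute constant $s\in(0,1)$ such that, if $u$ is a normalised solution on $B_R$, $R'<R$ and $\lvert h\rvert\leq R-R'$, then
\[ \int_{B_{R'}}\lvert u(x+h)-u(x)\rvert\,dx\lesssim_{R,R'}\lvert h\rvert^s. \]
In particular, the normalised solutions on $B_R$ are precompact in $L^1_{\mathrm{loc}}$. \end{lemma}
\begin{proof} Let $\zeta$ be a smooth cutoff and let $G=\zeta\chi_{\{u>w\}}$ for $\lvert w\rvert\leq1$. Then $\int G\,dw=\zeta(u+1)$, and
\[ a(w)\cdot\nabla G=\partial_w(\zeta m_w)+\chi_{\{u>w\}}a(w)\cdot\nabla\zeta. \]
Split the part of $G$ with frequency $\lvert\xi\rvert\sim N$ smoothly, according to whether or not $\lvert a(w)\cdot\xi\rvert\lesssim\tau N$. For each $\xi$, this condition holds on a set of $w$ of measure $\lesssim\tau^{1/(n-1)}$. The $w$-integral of the first piece therefore has $L^2$ norm $O(\tau^{1/(2n-2)})$. In the second piece, divide the equation by $ia(w)\cdot\xi$ and integrate by parts in $w$, using $m_{\pm1}=0$. The resulting multipliers have kernels of $L^1$ norm $O(\tau^{-C}N^{-1})$, so by \eqref{upper} this piece contributes $O(\tau^{-C}N^{-1})$ in $L^1$. Taking $\tau=N^{-1/(2C)}$ and summing over dyadic $N$ proves the lemma. \end{proof}

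For a Borel set $G$ and a symmetric convex body $K$, define
\[ D(G,K)=\frac1{\lvert K\rvert}\int m_{u(y)}\big(G\cap(y+K)\big)\,dy. \]
This measures the dissipation in $G$ at levels which $u$ takes nearby. It is additive in $G$, and under \eqref{rescale} it satisfies
\begin{equation}\label{Dscaling} D(x_0+TAG,TAK)=\delta T^{n-1}\lvert\det A\rvert\,\widetilde{D}(G,K). \end{equation}
The next lemma is Kruzhkov's doubling of variables \cite{kruzhkov}, with one dissipation term retained. The same term appears in Perthame's kinetic proof of uniqueness \cite{perthame}. It will be important that the shape of $K$ is arbitrary.

\begin{lemma}\label{doubling} If $u$ is a normalised solution on $B_2$, and $K\subseteq B_r$ with $r\leq1/10$, then $D(B_1,K)\lesssim r^s$. \end{lemma}
\begin{proof} Choose non-negative smooth functions $\zeta$ and $\varphi$, supported in $B_{5/4}$ and $2K$ respectively, with $\zeta=1$ on $B_1$, $\varphi\geq\chi_K/\lvert K\rvert$ and $\int\varphi\lesssim1$. Let
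\[ \Theta(x,y)=\zeta(x)\varphi(y-x),\qquad q(x,y)=\sgn(u(x)-u(y))\big(F(u(x))-F(u(y))\big). \]
By the definition of $m_k$, and since $q$ is symmetric,
\[ \int q\cdot\nabla_x\Theta\,dx=2\int\Theta(x,y)\,dm_{u(y)}(x),\qquad \int q\cdot\nabla_y\Theta\,dy\geq0. \]
Integrating in the remaining variables and adding gives
\[ 2D(B_1,K)\leq\iint q(x,y)\cdot\nabla\zeta(x)\,\varphi(y-x)\,dx\,dy. \]
Since $\lvert q\rvert\lesssim\lvert u(x)-u(y)\rvert$, the right-hand side is $\lesssim r^s$ by Lemma~\ref{averaging}. \end{proof}

The multilinear inequality to be used is the following.

\begin{theorem}[\cite{serre}]\label{serrethm} Let $S$ be a bounded, compactly supported field of symmetric positive semidefinite $n\times n$ matrices on $\mathbb{R}^n$, whose row-wise divergence is a measure of finite total variation $\lVert\dv S\rVert$. Then
\[ \int(\det S)^{1/(n-1)}\,dx\lesssim\lVert\dv S\rVert^{n/(n-1)}. \] \end{theorem}

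If $S=\sum_Tc_T\chi_T\,v_T\otimes v_T$ is a positive combination over unit tubes with directions $v_T$, this is the endpoint multilinear Kakeya inequality with the transversality weight $\lvert v_{T_1}\wedge\dotsb\wedge v_{T_n}\rvert$ squared. The next lemma is a form of Silvestre's oscillation estimate \cite{silvestre}. The use of Theorem~\ref{serrethm} in its proof follows Serre and Silvestre \cite{SS}.

\begin{lemma}\label{sup} Let $u$ be an entropy solution on $B(x,r)$, and suppose that \eqref{transverse} holds on $[k,k']$, where $k<k'$. There exists $\epsilon>0$, depending only on $k'-k$, the constant in \eqref{transverse}, and bounds for $u$, $k$, $k'$ and $\lVert F\rVert_{C^2}$, such that:
\begin{enumerate}
\item if $\lvert\{u>k\}\rvert\leq\epsilon r^n$, then $u\leq k'$ on $B(x,r/2)$;
\item if $\lvert\{u<k'\}\rvert\leq\epsilon r^n$, then $u\geq k$ on $B(x,r/2)$.
\end{enumerate} \end{lemma}
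\begin{proof} By scaling and symmetry, it is enough to prove (1) on $B_1$. Constants here may depend on the listed quantities. Let
\[ k_i=k'-2^{-i}(k'-k),\qquad r_i=\tfrac12+2^{-i-1},\qquad Y_i=\lvert\{u>k_i\}\cap B_{r_i}\rvert. \]
Let $\zeta$ be a non-negative cutoff supported in $B_{r_i}$, equal to 1 on $B_{r_{i+1}}$, with $\lvert\nabla\zeta\rvert\lesssim2^i$. Define
\[ S=\zeta\int_{k_i}^{k_{i+1}}\chi_{\{u>w\}}\,a(w)\otimes a(w)\,dw. \]
By \eqref{kinetic}, the divergence of the integral is
\[ a(k_{i+1})m_{k_{i+1}}-a(k_i)m_{k_i}-\int_{k_i}^{k_{i+1}}a'(w)m_w\,dw, \]
and $\int\zeta\,dm_w\lesssim2^iY_i$ for $w\in[k_i,k_{i+1}]$. Hence $\lVert\dv S\rVert\lesssim2^iY_i$. On $\{u>k_{i+1}\}\cap B_{r_{i+1}}$, by \eqref{transverse},
\[ \det S=\frac1{n!}\int_{[k_i,k_{i+1}]^n}\lvert a(w_1)\wedge\dotsb\wedge a(w_n)\rvert^2\,dw_1\dotsm dw_n\gtrsim2^{-in^2}. \]
Theorem~\ref{serrethm} gives $Y_{i+1}\leq C^{i+1}Y_i^{n/(n-1)}$. It follows that $Y_i\to0$ if $Y_0$ is sufficiently small. \end{proof}

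The last lemma of this section localises a solution with little dissipation to a thinner plank. The essential point is that $c_0$ does not depend on $\rho$.

\begin{lemma}\label{localisation} There is an absolute constant $c_0\in(0,1)$ such that, for each $\rho\in(0,1/2]$, there exists $\eta(\rho)\in(0,1)$ with the following property. Let $u$ be a normalised solution on $B_{1/2}$, with $(0,v)\in\supp m$ and $\mu(B_{1/2})<\eta(\rho)$. Then, whenever $\lvert v'-v\rvert\leq\rho$, the plank $c_0A_{v',\rho}B_1$ is contained in $B_{1/2}$, and $\lvert u-v\rvert\leq\rho/2$ on this plank. \end{lemma}
\begin{proof} Fix $\rho$, and suppose that $(u_j,F_j,v_j,v_j')$ are counterexamples whose dissipation tends to zero. By Lemma~\ref{averaging}, it may be assumed that $u_j\to U$ in $L^1_{\mathrm{loc}}$, $F_j\to F$ in $C^n$, $v_j\to v$ and $v_j'\to v'$. The limit $U$ has no dissipation. By \eqref{kinetic}, each set $\{U>w\}$ is therefore invariant, within $B_{1/2}$, under translation in the direction $a(w)$.

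Let $A=A_{v',\rho}$ and $\Pi=2c_0AB_1$. It will be shown that if $[k,k']\subseteq[v-\rho,v+\rho]$ has length $\rho/8$, then
\begin{equation}\label{dichotomy} U\leq k'\text{ on }\Pi\qquad\text{or}\qquad U>k\text{ on }\Pi. \end{equation}
Choose $k'>w_1>\dotsb>w_n>k$ equally spaced. The vectors $A^{-1}a(w_i)$ are bounded by Taylor's theorem, and their determinant has absolute value $\gtrsim1$ by \eqref{transverse}. Hence each $h\in2\Pi$ can be written as $\sum_it_ia(w_i)$ with $\lvert t_i\rvert\lesssim c_0$. If $c_0$ is small, the corresponding polygonal path from any point of $\Pi$ stays in $B_{1/2}$. For a.e.~$x\in\Pi$ with $U(x)>k'$, invariance gives $U(x+t_1a(w_1))>w_1>w_2$, and continuing along the path gives $U(x+h)>w_n>k$. By Fubini's theorem, this proves \eqref{dichotomy}.

Take $[k,k']=[v+\rho/8,v+\rho/4]$. If $U>k$ on $\Pi$, then Lemma~\ref{sup} gives $u_j\geq v+\rho/16$ near the origin for large $j$, which contradicts \eqref{support}. Therefore $U\leq v+\rho/4$ on $\Pi$, and similarly $U\geq v-\rho/4$ on $\Pi$. By Lemma~\ref{sup} again, $\lvert u_j-v_j\rvert\leq\rho/2$ on $\frac34\Pi$ for large $j$. This set eventually contains the plank for $u_j$, which is a contradiction. \end{proof}

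The plank in Lemma~\ref{localisation} has volume $\sim\rho^{n(n-1)/2}$. By scaling, it follows that for each $\rho\in(0,1/2]$ there exists $\kappa(\rho)>0$ such that, if $u$ is a normalised solution on $B(x,r)$ and $(x,v)\in\supp m$, then
\begin{equation}\label{clearing} \lvert\{y\in B(x,r):\lvert u(y)-v\rvert\leq\rho\}\rvert<\kappa(\rho)r^n\ \Longrightarrow\ \mu(B(x,r))\geq\kappa(\rho)r^{n-1}. \end{equation}

\section{Shocks}
The following inequality is the broad estimate. It says that if a solution dissipates at unit scale, then either a definite amount of the dissipation is on jumps of definite size, or the quantity in Lemma~\ref{doubling} is large.

\begin{theorem}\label{broad} For all $\eta,\sigma\in(0,1)$ there exists $c>0$ such that every normalised solution on $B_{20}$ with $\mu(B_{1/2})\geq\eta$ satisfies
\begin{equation}\label{broadbound} \mu\left\{x\in B_{1/2}:\overline{u}(x)-\underline{u}(x)\geq c\right\}+\sum_{j\geq0}2^{j\sigma}D\left(B_{10},B_{10\cdot2^{-j}}\right)\geq c. \end{equation} \end{theorem}

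\begin{remark}\label{higher} The restriction $n\leq4$ is needed only for the count of zeros at the end of the proof. When $n\geq5$, this count allows a gap in the values of $u$ to split repeatedly. I do not know whether Theorem~\ref{maintheorem} is true for $d\geq4$. \end{remark}

\begin{proof}[Proof of Theorem~\ref{broad}] All cubes below are dyadic cubes $Q$ which meet $B_{1/2}$ and have side $\ell(Q)=2^{-j}$ for some $j\geq0$. Their concentric dilates are taken to be open, and $5Q\subseteq B_{10}$. Choose smooth functions $\phi_Q$ with $\chi_{3Q}\leq\phi_Q\leq\chi_{5Q}$ and $\lvert\nabla\phi_Q\rvert\lesssim\ell(Q)^{-1}$, and define
\[ M_Q(w)=\ell(Q)^{1-n}\int\phi_Q\,dm_w. \]
Then $M_Q\geq0$ and $M_Q(\pm1)=0$. By \eqref{kinetic},
\begin{equation}\label{derivative} M_Q'(w)=-\ell(Q)^{1-n}\,a(w)\cdot\int\chi_{\{u>w\}}\nabla\phi_Q\,dx, \end{equation}
so $M_Q$ is $L$-Lipschitz for an absolute constant $L\geq1$. If $Q'$ is a proper subcube of $Q$ then $5Q'\subseteq3Q$. In particular, $M_{Q'}\leq2^{n-1}M_Q$ when $Q'$ is a child of $Q$.

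Let $\theta$ be a small absolute multiple of $\eta$, and with $\kappa$ as in \eqref{clearing}, set
\[ g=\frac{\theta\eta}{4L},\qquad g'=\min\Big\{g,\frac{\theta\kappa(g)}{4L}\Big\},\qquad \lambda_j=\epsilon2^{-j\sigma/2},\qquad \omega_j=\lambda_j^{1/16}. \]
Here $\epsilon>0$ is chosen last, sufficiently small in terms of $\eta$ and $\sigma$. In particular, $\sum_j\lambda_j^{1/256}$ is much smaller than $g'$. It may be assumed that the sum in \eqref{broadbound} is at most $\epsilon^3$, and it will be shown that
\begin{equation}\label{goal} \mu\left\{x\in B_{1/2}:\overline{u}(x)-\underline{u}(x)\geq2g'\right\}\geq\eta/2. \end{equation}
This implies the theorem, with $c=\min\{2g',\eta/2,\epsilon^3\}$.

Three exceptional sets will be removed from $B_{1/2}\times[-1,1]$. First, remove those $(x,v)$ for which
\begin{equation}\label{exc1} m_v(B(x,2^{-j}))<\theta\mu(B(x,2^{-j}))\quad\text{for some }j\geq0. \end{equation}
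For each $v$, the Besicovitch covering theorem shows that the set of such $x$ has $m_v$-measure $\lesssim\theta\mu(B_2)\lesssim\theta$. By the choice of $\theta$, the set removed has $m$-measure at most $\eta/4$.

Second, for each $j$, remove those $(x,v)$ for which $x$ lies in a cube $Q$ of side $2^{-j}$ with
\begin{equation}\label{exc2} \ell(Q)^{-n}\int_{5Q}M_Q(u(y))\,dy>\lambda_j^2. \end{equation}
The left-hand side of \eqref{exc2} is $\lesssim\ell(Q)^{1-n}D(5Q,B_{10\cdot2^{-j}})$, and $\mu(Q)\lesssim\ell(Q)^{n-1}$ by \eqref{upper}. The $m$-measure removed is therefore
\[ \lesssim\sum_j\lambda_j^{-2}D\left(B_{10},B_{10\cdot2^{-j}}\right)\leq\epsilon. \]

Third, let $Q$ have side $2^{-j-1}$, and suppose that $\mu(3Q)\geq\kappa(g')\ell(Q)^{n-1}$. Call an interval $W$ of length $\omega_j$ a window of $Q$ if it is an initial or final segment of a component of $\{M_Q>\lambda_{j+1}\}$ of length at least $g'$, and if $\int_WM_Q\leq\omega_j^{11/4}$. There are $\lesssim1/g'$ windows of $Q$. For each of them, remove those $(x,v)$ for which $x$ lies in a proper subcube $Q'$ of $Q$ with
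\begin{equation}\label{exc3} \int_WM_{Q'}(w)\,dw>\omega_j^{5/2}. \end{equation}
Any family of such $Q'$, with the dilates $5Q'$ pairwise disjoint, satisfies
\[ \sum\ell(Q')^{n-1}\leq\omega_j^{-5/2}m(3Q\times W)\leq\omega_j^{1/4}\ell(Q)^{n-1}. \]
By the Vitali covering lemma and \eqref{upper}, the $m$-measure removed for this window is $\lesssim\omega_j^{1/4}\ell(Q)^{n-1}$. For fixed $j$, the cubes $Q$ under consideration satisfy $\sum\ell(Q)^{n-1}\lesssim1/\kappa(g')$. The total removed at this stage is therefore $\lesssim(g'\kappa(g'))^{-1}\sum_j\omega_j^{1/4}$, which tends to zero with $\epsilon$.

If $\epsilon$ is small, the points $(x,v)\in\supp m$ which remain have $m$-measure at least $\eta/2$. Fix one of them. Let $Q_j$ be the cube of side $\ell_j=2^{-j}$ containing $x$, let $M_j=M_{Q_j}$, and let $I_j=(\alpha_j,\beta_j)$ be the component of $\{M_j>\lambda_j\}$ containing $v$. It will be shown by induction that $I_j$ exists, and that
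\begin{equation}\label{gap} [v-g',v+g']\subseteq I_j\quad\text{for all }j\geq0. \end{equation}
This will imply \eqref{goal}. Indeed, it gives $m_{v\pm g'}(5Q_j)>0$ for all $j$, so that $\underline{u}(x)\leq v-g'$ and $\overline{u}(x)\geq v+g'$.

Since $B_{1/2}\subseteq B(x,1)\subseteq3Q_0$ and \eqref{exc1} fails, $M_0(v)\geq\theta\eta$. The Lipschitz bound then gives $[v-2g,v+2g]\subseteq I_0$.

Suppose that $[v-h,v+h]\subseteq I_j$, where $h\in\{g,g'\}$. Since \eqref{exc2} fails and $M_j>\lambda_j$ on $I_j$,
\begin{equation}\label{rare} \lvert\{y\in5Q_j:u(y)\in I_j\}\rvert\leq\lambda_j\ell_j^n. \end{equation}
By \eqref{clearing} applied to $B(x,\ell_{j+1})$, and by the failure of \eqref{exc1},
\begin{equation}\label{lower} \mu(3Q_{j+1})\geq\kappa(h)\ell_{j+1}^{n-1},\qquad M_{j+1}(v)\geq\theta\kappa(h). \end{equation}
In particular $I_{j+1}$ exists. By \eqref{rare}, replacing $\{u>w\}$ by $\{u>v\}$ in the formula \eqref{derivative} for $M_{j+1}'(w)$ causes an error $O(\lambda_j)$ when $w\in I_j$. Hence there is a function
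\[ P_j(w)=M_{j+1}(v)+b_j\cdot(F(w)-F(v)),\qquad\lvert b_j\rvert\lesssim1, \]
such that
\begin{equation}\label{approx} \lvert M_{j+1}-P_j\rvert\lesssim\lambda_j\quad\text{on }[\alpha_j,\beta_j]. \end{equation}
Since $M_{j+1}\leq2^{n-1}M_j$, and since $M_j=\lambda_j$ at the endpoints of $I_j$,
\begin{equation}\label{ends} \lvert P_j(\alpha_j)\rvert+\lvert P_j(\beta_j)\rvert\lesssim\lambda_j,\qquad P_j(v)\geq\theta\kappa(g'). \end{equation}

Call $j$ a splitting step if some endpoint $\gamma$ of $I_{j+1}$ lies in $I_j$, at distance greater than $\lambda_j^{1/8}$ from both endpoints of $I_j$. At any other step, each endpoint moves inward by at most $\lambda_j^{1/8}$. At a splitting step, \eqref{approx} gives $\lvert P_j(\gamma)\rvert\lesssim\lambda_j$, and also $P_j\geq-O(\lambda_j)$ at the points $\gamma\pm\lambda_j^{1/2}$. Since $\lvert P_j''\rvert\lesssim1$, it follows that
\begin{equation}\label{double} \lvert P_j(\gamma)\rvert\lesssim\lambda_j,\qquad\lvert P_j'(\gamma)\rvert\lesssim\lambda_j^{1/2}. \end{equation}

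Suppose first that $n=3$. If $j$ were a splitting step, then by \eqref{ends} and \eqref{double}, the divided differences of $P_j$ at the nodes $\alpha_j,\gamma,\gamma,\beta_j$ would all be $\lesssim\lambda_j^{1/2-3/8}$. By Lemma~\ref{newton}, this contradicts the lower bound in \eqref{ends}. There are therefore no splitting steps, and \eqref{gap} follows from $\sum_j\lambda_j^{1/8}\leq g$.

Now suppose that $n=4$. If there is no splitting step, then \eqref{gap} follows in the same way. Otherwise let $j_1$ be the first one. Then $[v-g,v+g]\subseteq I_{j_1}$, so \eqref{lower} with $h=g$ and the Lipschitz bound give
\begin{equation}\label{restart} [v-2g',v+2g']\subseteq I_{j_1+1}. \end{equation}
By symmetry, it may be assumed that $\alpha_{j_1+1}$ is a splitting point. It will be shown that if $j<i$ are consecutive splitting steps, if $\gamma=\alpha_{j+1}$ is a splitting point at step $j$, and if \eqref{gap} holds up to index $i$, then every splitting point $\gamma'$ at step $i$ satisfies
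\begin{equation}\label{erosion} \gamma'\leq\alpha_{j+1}+2\lambda_j^{1/256}. \end{equation}
In particular $\gamma'<v$, so $\gamma'=\alpha_{i+1}$ and the claim can be applied again. The total inward movement of either endpoint after step $j_1$ is then $\lesssim\sum_j\lambda_j^{1/256}$, and \eqref{restart} closes the induction for \eqref{gap}.

To prove \eqref{erosion}, let $W=[\gamma,\gamma+\omega_j]$. By \eqref{approx} and \eqref{double}, $M_{j+1}\lesssim\omega_j^2$ on $W$. Together with \eqref{lower}, this shows that $W$ is a window of $Q_{j+1}$. Since \eqref{exc3} fails,
\[ \int_WM_{i+1}(w)\,dw\leq\omega_j^{5/2}. \]
There are no splitting steps strictly between $j$ and $i$, and $\sum_{l>j}\lambda_l^{1/8}<\omega_j/2$. Hence the right half of $W$ is contained in $I_i$, and by \eqref{approx} the average of $\lvert P_i\rvert$ over this half is $\lesssim\omega_j^{3/2}$. On $W$, the function $P_i$ is within $O(\omega_j^2)$ of its tangent line at $p=\gamma+\omega_j$. Therefore
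\begin{equation}\label{old} \lvert P_i(p)\rvert+\lvert P_i'(p)\rvert\lesssim\omega_j^{1/2}=\lambda_j^{1/32}. \end{equation}

If \eqref{erosion} fails, then $\gamma'-p\geq\lambda_j^{1/256}$. Consider the divided differences of $P_i$ over consecutive blocks of the five nodes
\[ p,\ p,\ \gamma',\ \gamma',\ \beta_i. \]
Those involving only $p$ are $\lesssim\lambda_j^{1/32}$ by \eqref{old}. Those not involving $p$ are $\lesssim\lambda_i^{1/2-2/8}\leq\lambda_j^{1/32}$, by \eqref{ends} and \eqref{double} at step $i$, since $\beta_i-\gamma'>\lambda_i^{1/8}$. The others are obtained from these by at most four rounds of the recursion for divided differences, each of which divides by a number at least $\gamma'-p$. They are therefore all $\lesssim\lambda_j^{1/32-4/256}=\lambda_j^{1/64}$. By Lemma~\ref{newton}, this contradicts $P_i(v)\geq\theta\kappa(g')$. This proves \eqref{erosion}, and hence the theorem. \end{proof}

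\section{Concentration}\label{concentration}

\begin{theorem}\label{continuity} If $u$ is a normalised solution on $B_2$, then
\[ \mu\left\{x\in B_{1/2}:\underline{u}(x)=\overline{u}(x)\right\}=0. \] \end{theorem}
\begin{proof} Let $c_0$ be the constant from Lemma~\ref{localisation}. Fix a power of two $\rho\leq c_0/200$, and let $\eta=\eta(\rho)$. Let $c$ be the constant from Theorem~\ref{broad} for this $\eta$ and for $\sigma=s/2$. All of these constants are absolute.

Consider the planks
\[ \Pi(x,v_0,\delta,T)=x+TA_{v_0,\delta}B_1, \]
where $x\in B_{1/2}$, $\delta$ is a sufficiently small power of $\rho$, $v_0\in\frac\delta2\mathbb{Z}\cap[-1,1]$, and $T\leq\delta$ is a power of two. The number $\delta$ will be called the amplitude. For $C>0$, let $C\Pi$ be the concentric dilate of $\Pi$. Call $\Pi$ admissible if $\lvert u-v_0\rvert\leq\delta$ on $100\Pi$. In this case, the function $\widetilde{u}$ in \eqref{rescale}, with $x_0=x$, is a normalised solution on $B_{100}$. By \eqref{upper} and \eqref{scaling},
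\begin{equation}\label{trivial} \mu(50\Pi)\lesssim\delta^2T^{n-1}\lvert\det A_{v_0,\delta}\rvert\sim\frac{\delta^2}{T}\lvert\Pi\rvert. \end{equation}
An admissible plank is called ``broad'' if $\widetilde{\mu}(B_{1/2})\geq\eta$, and ``narrow'' otherwise.

Let $E_\delta$ be the set of centres of broad planks of amplitude $\delta$, and let $N_\delta$ be the set of centres of admissible planks with $T=\delta$. Regarding $\mu$ as an outer measure, it will be shown that
\begin{equation}\label{summable} \sum_\delta\big(\mu(E_\delta)+\mu(N_\delta)\big)<\infty. \end{equation}

For fixed $v_0$ and $\delta$, the planks are balls in the coordinates $A_{v_0,\delta}^{-1}x$. For each $v_0$, choose a maximal disjoint family of admissible planks with $T=\delta$. Their doubles cover the centres of all such planks. They are contained in $B_1\cap\{\lvert u-v_0\rvert\leq\delta\}$ up to null sets, and these sets have bounded overlap as $v_0$ varies. By \eqref{trivial}, it follows that $\mu(N_\delta)\lesssim\delta$.

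To bound the broad part, fix $v_0$ and $\delta$, let $A=A_{v_0,\delta}$, and let $E_{\delta,v_0}$ be the corresponding part of $E_\delta$. By the Vitali covering lemma, there are broad planks $\Pi_i$, with lengths $T_i$, such that the sets $10\Pi_i$ are disjoint and the sets $50\Pi_i$ cover $E_{\delta,v_0}$. Let
\[ J_{\delta,v_0}=\left\{x\in B_1:v_0-\delta\leq\underline{u}(x),\ \ \overline{u}(x)\leq v_0+\delta,\ \ \overline{u}(x)-\underline{u}(x)\geq c\delta\right\}. \]
Apply Theorem~\ref{broad} to the rescaled solution on $\Pi_i$. By \eqref{scaling}, \eqref{Dscaling} and \eqref{trivial}, this gives
\[ \mu(50\Pi_i)\lesssim\mu(J_{\delta,v_0}\cap\Pi_i)+\delta\sum_{r\leq T_i}\left(\frac{T_i}{r}\right)^{s/2}D(10\Pi_i,10rAB_1), \]
where $r$ ranges over powers of two. The sets $10\Pi_i$ are disjoint subsets of $B_1$, and $10rAB_1$ is contained in a ball of radius $\lesssim r$. Summing over $i$ and using Lemma~\ref{doubling} yields
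\[ \mu(E_{\delta,v_0})\lesssim\mu(J_{\delta,v_0})+\delta\sum_{r\leq\delta}r^{s/2}\lesssim\mu(J_{\delta,v_0})+\delta^{1+s/2}. \]
There are $\lesssim\delta^{-1}$ values of $v_0$ for each $\delta$. Each point belongs to $J_{\delta,v_0}$ for $\lesssim1$ pairs $(\delta,v_0)$, since it determines $\delta$ up to a bounded factor and $v_0$ up to an error $\delta$. Hence
\[ \sum_\delta\mu(E_\delta)\lesssim\mu(B_1)+\sum_\delta\delta^{s/2}<\infty, \]
which verifies \eqref{summable}.

It remains to treat the narrow planks. For $\mu$-a.e.~$x$ there exists $v$ with $(x,v)\in\supp m$. Fix such a pair, with $x\in B_{1/2}$ and $\underline{u}(x)=\overline{u}(x)$. By \eqref{support}, this common value is $v$. For each $\delta$, let $v_\delta$ be a point of $\frac\delta2\mathbb{Z}$ nearest to $v$.

Suppose that $\Pi(x,v_\delta,\delta,T)$ is narrow, with $T<\delta$. Applying Lemma~\ref{localisation} to the rescaled solution, and composing the rescalings, gives
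\[ \lvert u-v\rvert\leq\rho\delta/2\quad\text{on }x+c_0TA_{v_{\rho\delta},\rho\delta}B_1. \]
Since $200\rho\leq c_0$ and $\lvert v-v_{\rho\delta}\rvert\leq\rho\delta/4$, the plank $\Pi(x,v_{\rho\delta},\rho\delta,2\rho T)$ is admissible. Each narrow step therefore doubles the ratio $T/\delta$.

For any small $\delta$, the plank $\Pi(x,v_\delta,\delta,T)$ is admissible for some $T\leq\delta$, since $\underline{u}(x)=\overline{u}(x)=v$. Starting from this plank, finitely many narrow steps lead either to a broad plank or to an admissible plank whose length equals its amplitude. Hence $x\in E_{\delta'}\cup N_{\delta'}$ for some $\delta'\leq\delta$. Since $\delta$ can be arbitrarily small, this holds for infinitely many $\delta'$. By \eqref{summable} and the Borel--Cantelli lemma, the set of such $x$ has $\mu$-measure zero. \end{proof}

\begin{proof}[Proof of Theorem~\ref{maintheorem}] Let $Z$ be the closed null set on which the determinant in \eqref{wronskian} vanishes. Then $m(\Omega\times Z)=0$, so for $\mu$-a.e.~$x\in\Omega\setminus J$ there exists $v\notin Z$ with $(x,v)\in\supp m$. Let $X$ be the set of $x\in\Omega\setminus J$ for which such a $v$ exists.

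It will first be shown, as in \cite{silvestre}, that $\underline{u}(x)=\overline{u}(x)=v$ for $x\in X$. By \cite{DOW}, $u$ has vanishing mean oscillation at $x$. There is therefore a sequence $r_i\to0$ such that $u(x+r_i\,\cdot)$ converges in $L^1(B_1)$ to a constant $k$. Lemma~\ref{sup} applies to all short intervals of levels near $v$. If $k<v$, it gives $\overline{u}(x)<v$, which contradicts \eqref{support}, and $k>v$ is excluded in the same way. Thus $k=v$. Applying Lemma~\ref{sup} just above and just below $v$ then gives $\underline{u}(x)=\overline{u}(x)=v$.

Now use \eqref{rescale} with $x_0=x$ and $v_0=v$. Choosing first $\delta$ and then $T$ sufficiently small makes $\widetilde{u}$ a normalised solution on $B_2$. By Theorem~\ref{continuity} and \eqref{scaling}, $x$ has a neighbourhood whose intersection with $X$ has $\mu$-measure zero. Countably many of these neighbourhoods cover $X$, so $\mu(X)=0$. \end{proof}

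It follows that the production of every entropy is given by the same formula as for solutions of bounded variation. Let $\nu$ be a unit normal to $J$, and let $u^\pm$ be the traces from \cite{DOW}, with $u^+$ taken on the side towards which $\nu$ points.

\begin{corollary} Under the assumptions of Theorem~\ref{maintheorem}, let $\Phi\in C^2(\mathbb{R})$, and let $\Psi:\mathbb{R}\to\mathbb{R}^n$ satisfy $\Psi'=\Phi'F'$. Then
\[ \dv\Psi(u)=\big(\Psi(u^+)-\Psi(u^-)\big)\cdot\nu\ \mathcal{H}^d\!\restriction_J. \]
In particular, if $\mathcal{H}^d(J)=0$, then $u$ conserves every entropy. \end{corollary}
\begin{proof} By \eqref{kinetic}, $\dv\Psi(u)=-\int\Phi''(k)m_k\,dk$, which is absolutely continuous with respect to $\mu$. The measure $\mu$ is concentrated on $J$ by Theorem~\ref{maintheorem}. It is absolutely continuous with respect to $\mathcal{H}^d$, since \eqref{kinetic} gives $\mu(B(x,r))=O(r^d)$ locally uniformly. Hence $\dv\Psi(u)$ has a density with respect to $\mathcal{H}^d$ on the rectifiable set $J$. At $\mathcal{H}^d$-a.e.~$x\in J$, the blow-ups of this measure converge to the density at $x$ times $\mathcal{H}^d$ on $\nu(x)^\perp$. The blow-ups of $u$ converge in $L^1_{\mathrm{loc}}$ to the function equal to $u^\pm(x)$ on the two sides of this hyperplane. Comparing the two limits identifies the density. \end{proof}

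\end{document}
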